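\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}
\title[The mass gap of the sine-Gordon model]{The mass gap of the sine-Gordon model and Debye screening in two dimensions}
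\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the massless sine-Gordon model on the plane has a mass gap for every $\beta<4\pi$ and every positive coupling. This range contains the bosonized form of two critical Ising models coupled through their spins. On the lattice, we prove exponential decay of correlations for every $\beta\le 8\pi$ and every positive activity. Thus the two-component Coulomb gas is Debye screened up to the Kosterlitz--Thouless threshold, which is optimal.

The proof does not use integrability or weak coupling. It rests on a formula for gluing squares with free boundary conditions in which every term has a sign, and on a multiscale argument that rules out long sign clusters.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bosonization turns two independent critical Ising models into a single free field. Bayraktaroglu, Izyurov, Virtanen and Webb \cite{BIVW} proved this for all primary fields in finitely connected planar domains. In their dictionary, the product of the two spins becomes a multiple of $:\!\cos(\Phi/\sqrt2)\!:$ and the sum of the two energies becomes a multiple of $:\!\cos(\sqrt2\Phi)\!:$, where $\Phi$ is the compactified Gaussian free field. They expect the correspondence to persist away from criticality. Perturbing the Ising models by either field adds a cosine to the free action, and one arrives at the \emph{massless sine-Gordon model}, with formal density
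\begin{equation}\label{eq:formal}
\exp\Big(-\frac1{2\beta}\int|\nabla\ph|^2+z\int:\!\cos\ph\!:\Big).
\end{equation}
The thermal perturbation gives $\beta=4\pi$. Coupling the two models through their spins gives $\beta=\pi$; see \cite{JSW} for the convergence from the lattice.

The basic prediction about \eqref{eq:formal} is that it generates a mass. The action has no mass term and is invariant under $\ph\mapsto\ph+2\pi$. Nevertheless, for $\beta<8\pi$ the field should settle in one well of the cosine and have exponentially decaying correlations. This is the starting point of Coleman's correspondence with the massive Thirring model \cite{Col}, and of the predicted exact spectrum \cite{DHN,Zam}. Expanding in $z$ turns \eqref{eq:formal} into the two-component Coulomb gas at inverse temperature $\beta$. In that language the prediction is \emph{Debye screening}, and $8\pi$ is the threshold found by Kosterlitz and Thouless \cite{KT}.

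On the mathematical side, Fr\"ohlich \cite{Fro} constructed the continuum model in finite volume for $\beta<4\pi$, which is the range where the gas is stable without further renormalization. Fr\"ohlich and Park \cite{FP} used correlation inequalities to take infinite volume limits. Screening has been established in two situations. The first is weak coupling: the expansions of Brydges \cite{Bry} and Brydges and Federbush \cite{BF} were adapted to two dimensions, for small $\beta$, by Yang \cite{Yang}. The second is the free fermion point $\beta=4\pi$, where Bauerschmidt and Webb \cite{BW} proved Coleman's correspondence and deduced exponential decay. Fractional charges and the near-critical Ising model at that point are treated in \cite{BMW,PVW}. In the opposite direction, screening fails on the lattice for large $\beta$ \cite{FS}, and for every $\beta>8\pi$ at small activity \cite{MK,Fal}.

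To our knowledge, screening was not known at the remaining values of $\beta<8\pi$, in the continuum or on the lattice at small activity. A sequence of intermediate phases between $4\pi$ and $8\pi$ has even been proposed \cite{GN}. For integer-valued height functions, Lammers \cite{Lam} proved a dichotomy between exponential decay and logarithmic fluctuations, with a non-explicit lower bound on the effective temperature in the second case. The preprints \cite{OA1,OA2} announce the critical exponent and the critical stiffness of the XY model. These works concern other models, and we do not use them.

In this article we prove mass generation in the continuum for all $\beta<4\pi$, and on the lattice for all $\beta\le8\pi$.

\subsection{The setup and the main results}
Fix $\beta>0$ and an \emph{activity} $\zeta>0$, and put
\[
\alpha=2-\frac{\beta}{4\pi}.
\]
For a finite set $\Lambda\subset\Z^2$, let $\av{\cdot}_\Lambda$ be the probability measure on $\R^\Lambda$ with density proportional to
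\begin{equation}\label{eq:lattice}
\exp\Big(-\frac1{2\beta}\sum_{\{x,y\}}(\ph_x-\ph_y)^2+\zeta\sum_{x\in\Lambda}\cos\ph_x\Big).
\end{equation}
The first sum runs over the edges of $\Z^2$, and $\ph=0$ outside $\Lambda$. We write $\E_0$ for the Gaussian measure obtained at $\zeta=0$, and $Z_\Lambda=\E_0\exp(\zeta\sum_{x\in\Lambda}\cos\ph_x)$.

We also need a version with free boundary conditions. An \emph{$N$-block} consists of an $N\times N$ square of sites together with $4N$ \emph{terminals}, placed at the midpoints of the edges leaving the square. The field lives on sites and terminals. Its weight is \eqref{eq:lattice}, with each half-edge counted twice in the first sum, and with cosines at the sites only. The weight is invariant under $\ph\mapsto\ph+2\pi$, and we normalize it on the quotient. Let $\theta^1,\theta^2,\theta^3,\theta^4$ be the averages of $\ph$ over the terminals of the right, top, left and bottom sides, and define
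\begin{equation}\label{eq:VP}
V(N)=\big\langle(\theta^1-\theta^3)^2\big\rangle,\qquad P(N)=\Big\langle\cos\frac{\theta^1+\theta^2+\theta^3+\theta^4}{4}\Big\rangle .
\end{equation}
At $\zeta=0$ one has $V=\beta$ and $P=0$. One should think of $V(N)$ and $P(N)$ as the effective values of $\beta$ and $\zeta$ at scale $N$.

For a function $f$ of the field, $\Lip_x(f)$ denotes its Lipschitz constant in the variable $\ph_x$. Our first result concerns the lattice.

\begin{thm}\label{th:lattice}
Let $\zeta>0$. Assume that $\beta\le8\pi$ or, more generally, that $V(N)<8\pi$ for some $N$. Then, as $\Lambda\uparrow\Z^2$, the measures $\av{\cdot}_\Lambda$ converge to a translation invariant probability measure with $\av{\ph_0^2}<\infty$. There are $C,m>0$ such that, under this measure, all local Lipschitz functions $f,g$ satisfy
\begin{equation}\label{eq:decay}
|\Cov(f,g)|\le C\sum_{x,y}\Lip_x(f)\Lip_y(g)\,e^{-m|x-y|}.
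\end{equation}
If $\beta<4\pi$ and $\zeta\le1$, one can take $m=c\,\zeta^{1/\alpha}$, with $c>0$ depending only on $\beta$.
\end{thm}

For the continuum model, let $\beta<4\pi$ and $z>0$, and let $D\subset\R^2$ be a bounded convex domain. Take
\begin{equation}\label{eq:scaling}
\Lambda=\eps^{-1}D\cap\Z^2,\qquad \zeta=z\eps^{\alpha},\qquad \ph(f)=\eps^2\sum_xf(\eps x)\ph_x .
\end{equation}
As $\eps\to0$, the law of $\ph$ converges to the usual sine-Gordon measure $\nu_D$, that is, the Dirichlet free field reweighted by $\exp(z\int_D:\!\cos\ph\!:)$. We recall why in Lemma \ref{lem:UV}.

\begin{thm}\label{th:cont}
Let $0<\beta<4\pi$ and $z>0$. As $D\uparrow\R^2$, the measures $\nu_D$ converge to a Euclidean invariant, reflection positive probability measure $\nu$ on $\mathcal S'(\R^2)$. The Osterwalder--Schrader Hamiltonian of $\nu$ has a unique ground state, and the rest of its spectrum begins at
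\[
m=m_\beta\, z^{1/\alpha},\qquad 0<m_\beta<\infty .
\]
\end{thm}

We make three comments. First, Theorem \ref{th:lattice} is Debye screening in its usual form. The charges $q_x$ of the Coulomb gas have correlations $-\zeta^2\av{\sin\ph_x\sin\ph_y}$ for $x\ne y$, and these decay exponentially. A test charge of any strength $\gamma$ has finite free energy $-\log\av{e^{\ii\gamma\ph_x}}$, by Lemma \ref{lem:ginibre}, and two test charges interact exponentially weakly. By \cite{MK}, the value $8\pi$ cannot be increased.

Second, the hypothesis $V(N)<8\pi$ is a finite-size criterion with the conjectured sharp constant. At any $(\beta,\zeta)$ where screening fails, $V(N)\ge8\pi$ for all $N$. This is the inequality behind the universal jump of Nelson and Kosterlitz \cite{NK}.

Third, the case $\beta=\pi$ of Theorem \ref{th:cont} says that the field theory of two critical Ising models with a spin-spin coupling is massive. We do not compute $m_\beta$, and we do not treat the continuum model for $4\pi<\beta<8\pi$. The restriction $\beta<4\pi$ enters only through the finite volume estimate of Lemma \ref{lem:UV}.

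\subsection{Outline of the proof}
Given $N$, tile $\Z^2$ by $N\times N$ squares $Q_i$, $i\in\Z^2$, and let $\Theta_i$ be the average of $\ph$ over $Q_i$. Both theorems follow from a statement with uniform constants.

\begin{thm}\label{th:key}
For $\beta>0$, $v<8\pi$ and $p>0$ there is $K=K(\beta,v,p)$ with the following property. Suppose that $V(N_0)\le v$ and $P(N_0)\ge p$ for some $\zeta$ and $N_0$. Then there is $N\in[N_0,KN_0]$ such that, for every finite $\Lambda$ and all $i,j$,
\[
\av{e^{\Theta_i/2}}_\Lambda\le C,\qquad 0\le\av{\Theta_i\Theta_j}_\Lambda\le Ce^{-c|i-j|}.
\]
The constants $c,C>0$ depend only on $\beta$ and on an upper bound for $Z_R$, where $R$ is a $5N\times N$ rectangle.
\end{thm}

The deduction is carried out in Section \ref{sec:prelim}, which also collects the correlation inequalities that we need.

The proof of Theorem \ref{th:key} has three parts. In Section \ref{sec:glue}, we establish one-sided versions of the two Kosterlitz--Thouless flow equations. As long as $V<8\pi$, the quantity $P$ grows whenever it is small. As long as $P$ is not small, $V$ strictly decreases. Hence after boundedly many doublings of the scale, $V$ is close to $0$ and $P$ is close to $1$. Comparing with free boundary conditions goes back to \cite{FP}, and the idea of exploiting the defect in a subadditive inequality comes from homogenization \cite{AS}.

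In Section \ref{sec:laplace}, we show that the block averages then obey the same exponential moment bounds as white noise, for test functions that are essentially one-dimensional.

Correlation inequalities of this type do not control the rate of decay, so a further argument is needed. It is given in Section \ref{sec:decay}. A long cluster of constant sign biases the field along a path, and we show that the bias is incompatible with the white noise bounds. This uses the principle that a curve is either very long or nearly straight at some scale \cite{Jones,AB}. Related arguments appear in the problem of detecting a trail in noise \cite{ACHZ,BP}.

Throughout, $c$ and $C$ denote positive constants that may change from line to line. They may depend on $\beta$, but not on $\zeta$, $N$ or $\Lambda$ unless we say so.

\section{Correlation inequalities and ultraviolet bounds: Proof of Theorems \ref{th:lattice} and \ref{th:cont} given Theorem \ref{th:key}}\label{sec:prelim}

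The results of the first three subsections are known or are simple variants of known results. We include proofs in the form in which they will be used.

\subsection{Inequalities of Ginibre type}
Let $Q$ be a positive definite quadratic form on $\R^n$, and let $\zeta_x\ge0$. Consider the probability measure proportional to $\exp(-\frac12Q(\ph)+\sum_x\zeta_x\cos\ph_x)\,d\ph$, and put $F(b)=\av{e^{\ii b\cdot\ph}}$. Part (i) below is due to Ginibre \cite{Gin} and Fr\"ohlich and Park \cite{FP}. Part (ii) is the analogue of an inequality of Regev and Stephens-Davidowitz \cite{RSD}, with the same proof.

\begin{lem}\label{lem:ginibre}
\emph{(i)} As a function of $Q$ and of the $\zeta_x$, the quantity $F(b)$ is nondecreasing, while $\av{e^{b\cdot\ph}}$ and $\av{(b\cdot\ph)^2}$ are nonincreasing.

\emph{(ii)} For all $a,b$, one has $F(b)\ge\exp(-\frac12\av{(b\cdot\ph)^2})$ and
\begin{equation}\label{eq:rsd}
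F(a+b)F(a-b)\ge F(a)^2F(b)^2 .
\end{equation}
\end{lem}

\begin{proof}
Write two independent samples as $u+v$ and $u-v$. The density of $(u,v)$ is proportional to $e^{-Q(u)-Q(v)}\exp(2\sum_x\zeta_x\cos u_x\cos v_x)$. Expanding the last factor shows that $(G,G')\mapsto\E[G(u)G'(v)]$ is a positive semidefinite bilinear form on real functions.

The differences between the two samples of $\cos(b\cdot\ph)$, $\cosh(b\cdot\ph)$ and $(b\cdot\ph)^2$ are, respectively,
\[
-2\sin(b\cdot u)\sin(b\cdot v),\qquad2\sinh(b\cdot u)\sinh(b\cdot v),\qquad4(b\cdot u)(b\cdot v).
\]
Thus the covariance of two such functions, with possibly different vectors $b$, has the sign of the product of the prefactors. The derivatives in $Q$ and $\zeta_x$ are covariances of this kind, which gives (i). In particular, $F$ is bounded below by its Gaussian value and is positive.

The kernel $F(a+b)F(a-b)=\E[\cos(2a\cdot u)\cos(2b\cdot v)]$ is positive semidefinite in $(a,b)$. The Cauchy--Schwarz inequality at the points $(a+b)/2$ and $(a-b)/2$ is \eqref{eq:rsd}. Taking $a=b$ and iterating gives $F(b)\ge F(2^{-k}b)^{4^k}$, and we let $k\to\infty$.
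\end{proof}

We will use the lemma in two limiting situations. Identifying two vertices, or pinning a vertex to $0$, is the limit of adding $\kappa(\ph_x-\ph_y)^2$ or $\kappa\ph_x^2$ to $Q$ with $\kappa\to\infty$. The measure on a block is the limit of adding $\kappa\ph_x^2$ at one vertex with $\kappa\to0$. In the latter case $F(b)$ is defined when $\sum_xb_x\in\Z$, while $\av{e^{b\cdot\ph}}$ and $\av{(b\cdot\ph)^2}$ are defined when $\sum_xb_x=0$. For a block with $\zeta>0$ all values $F(b)$ are positive, because the expansion of the numerator in powers of $\zeta$ has nonnegative terms, not all zero.

\subsection{Sign clusters}
Given $\ph$, open each edge $\{x,y\}$ independently with probability $1-\exp(-2(\ph_x\ph_y)_+/\beta)$, and let $\omega$ be the set of open edges. Given $|\ph|$, the signs form an Ising model with couplings $|\ph_x||\ph_y|/\beta$, and $\omega$ is its random-cluster representation \cite{Gri}. So, given $(|\ph|,\omega)$, the clusters of $\omega$ carry independent uniform signs. In particular, all moments $\av{\ph_{x_1}\cdots\ph_{x_k}}_\Lambda$ are nonnegative. The next lemma is the absolute value FKG property, cf.\ \cite{LO}.

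\begin{lem}\label{lem:fkg}
The pair $(|\ph|,\omega)$ is positively associated under $\av{\cdot}_\Lambda$, and its law is stochastically increasing in $\Lambda$. In particular, $\av{\ph_x\ph_y}_\Lambda$ increases with $\Lambda$.
\end{lem}

\begin{proof}
The density of $|\ph|$ is a product of one-site factors times an Ising partition function. By Griffiths' inequalities, the mixed second derivatives of its logarithm are nonnegative. Hence $|\ph|$ is positively associated, and conditioning it to vanish on a set decreases it stochastically. Given $|\ph|$, the law of $\omega$ is positively associated and increasing in $|\ph|$. The claims follow by conditioning on $|\ph|$.
\end{proof}

For a cluster $\cC$ and $i\in\Z^2$, define the \emph{mass}
\[
\mu_i(\cC)=N^{-2}\sum_{x\in\cC\cap Q_i}|\ph_x| .
\]
Let $R$ be a rectangle made of five squares in a row, with end squares $Q_i$ and $Q_j$. Put
\[
X_R=N^{-2}\sum_{x\in Q_i}|\ph_x|\,\one\{x\text{ is joined to }Q_j\text{ by an open path in }R\}.
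\]

\begin{lem}\label{lem:rect}
If $R\subset\Lambda$, then $\av{X_R}_\Lambda\ge cZ_R^{-2}$ and $\av{\Theta_i\Theta_j}_\Lambda\ge cZ_R^{-2}$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:fkg}, we may take $\Lambda=R$. Let $Y=\sum_\cC\mu_i(\cC)\mu_j(\cC)$ and $T^2=\sum_\cC\mu_j(\cC)^2$. These are the conditional expectations of $\Theta_i\Theta_j$ and $\Theta_j^2$ given $(|\ph|,\omega)$, and $Y\le X_RT$. Standard bounds on the Green's function of the rectangle give $\E_0Y\ge c$, $\E_0Y^2\le C$ and $\E_0T^2\le C$, uniformly in $N$. By the Paley--Zygmund and Chebyshev inequalities, the event $A=\{Y\ge c,\ X_R\ge c\}$ has $\PP_0(A)\ge c$, for a suitable $c$.

Let $X=\zeta\sum_{x\in R}\cos\ph_x$. All moments of $X$ under $\E_0$ are nonnegative, so $\av{e^{-2X}}_R=\E_0e^{-X}/\E_0e^X\le1$. Therefore $\PP_0(A)=Z_R\av{\one_Ae^{-X}}_R\le Z_R\av{\one_A}_R^{1/2}$.
\end{proof}

\subsection{Ultraviolet bounds}
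We begin with an electrical estimate. A flow on a block is described by the vectors $a_i=(a_i^1,\dots,a_i^4)$ of currents leaving each site $i$ to the right, top, left and bottom. Its energy is $\frac12\sum_i|a_i|^2$. By Thomson's principle, the Gaussian variance of a linear functional with coefficients summing to zero is at most $\beta$ times the energy of any flow having these coefficients as sources. Call a site of an $M$-block \emph{central} if its distance to the sides is at least $M/4$. There are at least $M^2/9$ central sites.

\begin{lem}\label{lem:flow}
For each central site $i_0$ of an $M$-block there is a unit flow from $i_0$, delivering $1/(4M)$ to each terminal, such that
\[
\frac12\sum_i|a_i|^2\le\frac{\log M}{2\pi}+C,\qquad\sum_i(a_i^1+a_i^3)^2\le C .
\]
\end{lem}

\begin{proof}
Start with the unit flow given by the gradient of the potential kernel of $\Z^2$. At distance $r\ge1$ from $i_0$, it differs by $O(r^{-2})$ from the radial field of modulus $1/(2\pi r)$, see \cite[Section 4.4]{LL}. So it satisfies both bounds and delivers $O(1/M)$ to each terminal. To correct the terminal values, spread each discrepancy evenly along the row or column of its terminal, and then cancel the resulting sources along rows and columns. This uses a current $O(1/M)$ on every edge, and changes both sums by $O(1)$.
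\end{proof}

The following proof uses the martingale method of \cite{LRV}.

\begin{lem}\label{lem:UV}
Let $\beta<4\pi$.

\emph{(i)} If $\Lambda$ is the set of lattice points in a convex domain of diameter at most $N$, where $N\ge1$, then $\log Z_\Lambda\le C(\zeta N^\alpha+\zeta^2N^{2\alpha})$.

\emph{(ii)} If $1\le\zeta N^\alpha\le4$, then $P(N)\ge c$.

\emph{(iii)} In the setting \eqref{eq:scaling}, the law of $\ph$ converges to $\nu_D$ as $\eps\to0$.
\end{lem}

\begin{proof}
(i) Let $p_s$ be the Dirichlet heat kernel in $\Lambda$, let $\tau$ be the exit time of the corresponding walk, and let $d(x)$ be one plus the distance from $x$ to the boundary of the domain. We use the standard bounds
\[
\int_0^sp_r(x,x)\,dr\ge\frac{\log(1+s\wedge d(x)^2)}{4\pi}-C,\qquad\PP_x(\tau>s)\le Ce^{-cs/N^2},
\]
as well as $\E_x\tau\le CNd(x)$ and $\#\{x:d(x)\le k\}\le CNk$, which follow from convexity.

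Realize the Gaussian field as $\ph^0$, where $\ph^s$ has covariance $\beta\int_s^\infty p_r\,dr$ and independent increments in $s$. Put
\[
w_s(x)=\exp\Big(-\frac\beta2\int_0^sp_r(x,x)\,dr\Big),\qquad X_s=\zeta\sum_xw_s(x)\cos\ph^s_x .
\]
As $s$ decreases from $\infty$ to $0$, $X_s$ is a continuous martingale. It ends at $X_0=\zeta\sum_x\cos\ph_x$ and starts from $X_\infty\le C\zeta\sum_xd(x)^{-\beta/4\pi}\le C\zeta N^\alpha$. Its quadratic variation is at most
\begin{multline*}
\beta\zeta^2\int_0^\infty\sum_{x,y}w_s(x)w_s(y)p_s(x,y)\,ds\le\beta\zeta^2\int_0^\infty\sum_xw_s(x)^2\,\PP_x(\tau>s)\,ds\\
\le C\zeta^2N^2\int_0^\infty\frac{e^{-cs/N^2}\,ds}{(1+s)^{\beta/4\pi}}+C\zeta^2\sum_xd(x)^{-\beta/2\pi}\E_x\tau\le C\zeta^2N^{2\alpha}.
\end{multline*}
The last step uses $\beta<4\pi$. This deterministic bound implies (i).

(ii) Write $P(N)$ as a ratio of two expectations under the Gaussian measure on the block, and expand both in powers of $\zeta$. All terms are nonnegative. The denominator is bounded term by term by $Z_\Lambda$, with $\Lambda$ the $N\times N$ square, because free boundary conditions give larger variances. So it is at most $C$. By Lemma \ref{lem:flow}, the first order term of the numerator is at least $c\zeta N^2N^{-\beta/4\pi}\ge c$.

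(iii) The same estimates show that the quadratic variation accumulated over $s\le\delta\eps^{-2}$ tends to $0$ with $\delta$, uniformly in $\eps\le\sqrt\delta$. For fixed $\delta$, the local central limit theorem shows that $(\ph,X_{\delta\eps^{-2}})$ converges in law to $(\ph,zI_\delta)$. Here $\ph$ is the continuum Dirichlet free field with covariance $\beta(-\Delta)^{-1}$, and
\[
I_\delta=c_\beta\,\delta^{-\beta/8\pi}\int_D\exp\Big(\frac\beta2\int_0^\delta\Big(\frac1{4\pi r}-p^D_r(x,x)\Big)dr\Big)\cos\ph^\delta(x)\,dx ,
\]
where $p^D$ is the continuum heat kernel, $\ph^\delta$ is the corresponding regularization, and $c_\beta$ is a lattice constant. The boundary layer is negligible by the integrability of $d^{-\beta/4\pi}$. The martingale $I_\delta$ is bounded in $L^2$, and its limit is, by definition, $\int_D:\!\cos\ph\!:$. Finally, $e^{X_0}$ is bounded in $L^2$ by (i), applied with $2\zeta$.
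\end{proof}

\subsection{Proof of Theorems \ref{th:lattice} and \ref{th:cont} given Theorem \ref{th:key}}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
We have $V(N)\le\beta$ and $P(N)>0$ for all $N$. If $\beta\le8\pi$, then $V(2)<8\pi$ by Lemma \ref{lem:Vdrop} below. So in all cases Theorem \ref{th:key} applies. Since the covariances are nonnegative, it gives $\av{\ph_x\ph_y}_\Lambda\le CN^4e^{-c|x-y|/N}$ for all $\Lambda$.

The characteristic functions decrease with $\Lambda$ by Lemma \ref{lem:ginibre}. As the variances are bounded, the measures converge. The limit does not depend on the exhaustion, so it is translation invariant.

The density \eqref{eq:lattice} is log-supermodular, so $\ph$ is positively associated. If $\hat f=\sum_x\Lip_x(f)\ph_x$, then both $\hat f+f$ and $\hat f-f$ are increasing. This yields Newman's inequality \cite{New},
\begin{equation}\label{eq:newman}
|\Cov(f,g)|\le\Cov(\hat f,\hat g),
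\end{equation}
and \eqref{eq:decay} follows.

If $\beta<4\pi$ and $\zeta\le1$, take $N_0=\lceil\zeta^{-1/\alpha}\rceil$ and $v=\beta$. By Lemma \ref{lem:UV}, we have $P(N_0)\ge c$, and then $Z_R\le C$ for every $N\le KN_0$. Thus all constants in Theorem \ref{th:key} depend only on $\beta$, and $N$ is comparable to $\zeta^{-1/\alpha}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cont}]
In the setting \eqref{eq:scaling}, the mesh $\eps N$ of the tiling just obtained is comparable to $z^{-1/\alpha}$. Since the moments of the field are nonnegative, Theorem \ref{th:key} bounds every moment of $\ph(f)$ in terms of a Schwartz norm of $f$, uniformly in $D$ and in small $\eps$. The characteristic functionals of $\nu_D$ decrease with $D$. By the Bochner--Minlos theorem their limit defines a measure $\nu$, and the moments converge too.

The limit does not depend on the exhaustion. The description of $\nu_D$ in Lemma \ref{lem:UV} is covariant under Euclidean motions, so $\nu$ is Euclidean invariant. Reflection positivity is inherited from the lattice measures in symmetric squares.

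Let $G=u(\ph(f_1),\dots,\ph(f_k))$, where $u$ is real, bounded and Lipschitz, and the $f_l$ are smooth and compactly supported in the upper half-plane. By \eqref{eq:newman} and Theorem \ref{th:key}, the covariance under $\nu$ between the reflection of $G$ and its translate by $s$ in the vertical direction is at most $C_Ge^{-cz^{1/\alpha}s}$. So the spectral measure of the Hamiltonian in the vector $G-\nu(G)$ is supported in $[cz^{1/\alpha},\infty)$. These vectors span a dense subspace of the orthogonal complement of the constant. This proves uniqueness of the ground state and $m\ge cz^{1/\alpha}$.

If $m$ were infinite, the Hilbert space would be one-dimensional, and the fields on the two sides of a line would be independent. This contradicts Lemma \ref{lem:rect} with $N=\lfloor1/\eps\rfloor$. Finally, a dilation by $\lambda$ replaces $z$ by $\lambda^{-\alpha}z$ in \eqref{eq:scaling}, so $m$ is proportional to $z^{1/\alpha}$.
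\end{proof}

\section{Gluing blocks and the flow to strong coupling}\label{sec:glue}

\subsection{The characteristic function of a block}
Let $\theta=(\theta^1,\dots,\theta^4)$, and let $e_1,\dots,e_4$ be the standard basis of $\R^4$. The \emph{charge} of $a\in\R^4$ is $q(a)=a^1+\dots+a^4$, and $a$ is \emph{neutral} if $q(a)=0$. From now on,
\[
F(a)=\av{e^{\ii a\cdot\theta}}\quad\text{for }q(a)\in\Z,\qquad\Var(b)=\av{(b\cdot\theta)^2}\quad\text{for neutral }b,
\]
and $\Cov(b,b')$ is the associated bilinear form. The function $F$ is even, is invariant under the symmetries of the square, and takes values in $(0,1]$. With $g=\frac14(1,1,1,1)$, we have $P(N)=F(g)$.

For neutral $b$, consider the flow whose horizontal current is the same in every row and interpolates linearly between its boundary values, and similarly for the vertical current. By convexity, its energy is at most $|b|^2/2$. A similar flow handles $\Theta-\theta^1$, where $\Theta$ is the average of $\ph$ over the sites. Lemma \ref{lem:ginibre} then gives
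\begin{equation}\label{eq:gauss}
\av{e^{b\cdot\theta}}\le e^{\beta|b|^2/4},\qquad\av{e^{\lambda(\Theta-\theta^1)}}\le e^{\beta\lambda^2/2}.
\end{equation}

The neutral vectors have the basis
\[
B=e_1-e_3,\qquad B'=e_2-e_4,\qquad W=e_1-e_2+e_3-e_4,
\]
which is orthogonal for $\Cov$ by symmetry. We have $\Var(B)=\Var(B')=V(N)\le\beta$, and we put $U(N)=\Var(W)\le2\beta$. Expanding $b$ in this basis gives
\begin{equation}\label{eq:varb}
\Var(b)\le\tfrac12V(N)|b|^2+\tfrac12\beta(b^1+b^3)^2 .
\end{equation}

\begin{lem}\label{lem:F}
\emph{(i)} For each $a$, the form $H_a(b,b')=\partial_b\partial_{b'}\log F(a)+\Cov(b,b')$ is positive semidefinite on neutral vectors.

\emph{(ii)} For $q\in\Z$ and neutral $b$, one has $F(qg+b)\ge F(qg)e^{-\Var(b)/2}$.

\emph{(iii)} Any sequence of blocks, with fixed $\beta$ and arbitrary $N$ and $\zeta$, has a subsequence along which $F$ and its first two derivatives in neutral directions converge locally uniformly. For the limit there is an integer $d\ge0$ such that $F(a)>0$ if and only if $q(a)\in d\Z$, and \emph{(i)} holds wherever $F>0$.
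\end{lem}

\begin{proof}
For (i), replace $b$ by $sb$ in \eqref{eq:rsd} and expand to second order in $s$. By (i), the function $b\mapsto\log F(qg+b)+\Var(b)/2$ is convex. It is invariant under the symmetries of the square, which fix no nonzero neutral vector. So its minimum is at $b=0$, which is (ii).

By \eqref{eq:gauss}, the derivatives of $F$ of each order are uniformly bounded, and this gives compactness. The limit satisfies \eqref{eq:rsd} and is positive on neutral vectors. Hence the set where it is positive is a subgroup containing all neutral vectors.
\end{proof}

\subsection{The gluing formula}
Place $N$-blocks at the vertices $i$ of a finite connected subgraph of $\Z^2$. Identifying the facing terminals of an $M\times M$ array, and integrating out the field there, produces the $MN$-block. We compare this with a weaker coupling. For $t>0$, let $\av{\cdot}_t$ be the measure obtained from the separate blocks by inserting, for each edge $\{i,k\}$, the factor
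\begin{equation}\label{eq:coupling}
\exp\Big(-\frac t2(\theta_i^s-\theta_k^{s'})^2\Big),
\end{equation}
where $s$ and $s'$ are the two facing sides. Identifying the terminals adds a larger quadratic form. So by Lemma \ref{lem:ginibre}, the large block has larger characteristic function and smaller variances than $\av{\cdot}_t$, and than the uncoupled blocks.

For a real flow $j$ on the edges of the graph, let $j_i\in\R^4$ be the vector of currents leaving $i$, with zero entries on the sides that are not glued.

\begin{lem}\label{lem:glue}
If $a=(a_i)$ has integer total charge, then $\av{\exp(\ii\sum_ia_i\cdot\theta_i)}_t=\cZ(a)/\cZ(0)$, where
\begin{equation}\label{eq:flux}
\cZ(a)=\int e^{-|j|^2/2t}\prod_iF(a_i+j_i)\,dj .
\end{equation}
The integral is over the flows for which all the charges $q(a_i+j_i)$ are integers. These form countably many translates of the space of divergence-free flows, and $dj$ is Lebesgue measure on each translate.
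\end{lem}

\begin{proof}
Write $\theta_i=\xi_i+2\pi n_i(1,1,1,1)$, with $n_i\in\Z$ and $\xi_i^1\in(-\pi,\pi]$. The measure for separate blocks is the counting measure in $n$ times the law of independent variables $\xi_i$. The factor \eqref{eq:coupling} is proportional to $\int_\R\exp(-j^2/2t+\ii j(\theta_i^s-\theta_k^{s'}))\,dj$. For fixed $\xi$, sum over $n$ modulo constants by Poisson's formula. This restricts $j$ as stated. Averaging over $\xi$ then gives \eqref{eq:flux}.
\end{proof}

For a fixed graph and fixed $t$, we have $c\le\cZ(0)\le C$, by $F\le1$ and Lemma \ref{lem:F}(ii).

\subsection{The growth of \texorpdfstring{$P$}{P}}
The next lemma is the energy--entropy argument of Kosterlitz and Thouless. It is the only place where the number $8\pi$ appears.

\begin{lem}\label{lem:Pgrow}
One has $P(2N)\ge cP(N)$. Moreover, for each $v<8\pi$ there are $\delta>0$ and a power of two $M$, depending only on $\beta$ and $v$, such that
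\[
V(N)\le v\ \text{ and }\ P(N)\le\delta\quad\Longrightarrow\quad P(MN)\ge2P(N).
\]
\end{lem}

\begin{proof}
Consider an $M\times M$ array. Let $a^{\rm ext}$ equal $1/(4M)$ on the outer sides and $0$ on the inner sides. Then $P(MN)\ge\cZ(a^{\rm ext})/\cZ(0)$.

Fix a central $i_0$, and let $(a_i)$ be the flow of Lemma \ref{lem:flow}. Write $a_i=a_i^{\rm ext}+J_i$, where $J$ is a flow on the inner edges. Then $q(a_i)=\one_{i=i_0}$, and $|J|^2\le(\log M)/2\pi+C$. By Lemma \ref{lem:F}(ii) and \eqref{eq:varb},
\begin{equation}\label{eq:cost}
e^{-|J|^2/2t}\prod_iF(a_i)\ge c_t\,M^{-(V(N)+1/t)/4\pi}\,P(N),
\end{equation}
where $c_t$ depends only on $\beta$ and $t$.

For an integer $d\ge0$, let $\cZ_d$ be the contribution to $\cZ(0)$ of the flows $k$ whose charges all lie in $d\Z$. Consider the contribution to $\cZ(a^{\rm ext})$ of the flows $J+k$, with $k$ in the same set. By the arithmetic-geometric mean inequality and \eqref{eq:rsd},
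\[
\frac12\sum_\pm e^{-|J\pm k|^2/2t}\prod_iF(a_i\pm k_i)\ge e^{-(|J|^2+|k|^2)/2t}\prod_iF(a_i)F(k_i).
\]
So this contribution is at least $\cZ_d$ times the left side of \eqref{eq:cost}. Taking $M=2$ and $d=t=1$ proves the first claim.

If $d\ne1$, different choices of $i_0$ give disjoint sets of flows, since $i_0$ is the only block whose charge is not in $d\Z$. We may therefore sum over $i_0$. Choose $t$ with $v+1/t<8\pi$, and then $M$ so large that $c_tM^{2-(v+1/t)/4\pi}\ge36$. When $V(N)\le v$, we obtain
\begin{equation}\label{eq:growth}
P(MN)\ge4P(N)\,\cZ_d/\cZ(0)\qquad\text{for every }d\ne1 .
\end{equation}

If no $\delta$ works, there is a sequence of blocks with $V(N)\le v$, $P(N)\to0$ and $P(MN)<2P(N)$. Pass to a limit as in Lemma \ref{lem:F}(iii). The limit vanishes at $g$, so its integer $d$ is not $1$. For this $d$, dominated convergence gives $\cZ_d/\cZ(0)\to1$, contradicting \eqref{eq:growth}.
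\end{proof}

\subsection{The decrease of \texorpdfstring{$V$}{V}}
The next lemma says that free charges polarize and lower the variance.

\begin{lem}\label{lem:Vdrop}
One has $V(2N)\le V(N)$ and $U(2N)\le\frac14U(N)+\frac12V(N)$. Moreover, for all $p,\eta>0$ there is $\delta=\delta(\beta,p,\eta)>0$ such that
\[
P(N)\ge p\ \text{ and }\ V(N)\ge\eta\quad\Longrightarrow\quad V(2N)\le V(N)-\delta .
\]
\end{lem}

\begin{proof}
Consider a $2\times2$ array. The functional $W\cdot\theta$ of the large block equals $\frac14\sum_i(W\pm B\pm B')\cdot\theta_i$, for suitable signs. Comparison with the uncoupled blocks gives the bound on $U$.

The functional $B\cdot\theta$ of the large block equals $\frac12\sum_iB\cdot\theta_i$. Compare with $\av{\cdot}_t$ at $t=1$. In \eqref{eq:flux}, take $a_i=sB$ for all $i$ and differentiate twice at $s=0$. Since $\Var(B)=V(N)$, this gives
\begin{equation}\label{eq:gain}
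V(N)-V(2N)\ge\frac1{4\cZ(0)}\int e^{-|j|^2/2}\,G(j)\prod_iF(j_i)\,dj,
\end{equation}
where
\[
G(j)=\sum_iH_{j_i}(B,B)+\Big(\sum_i\partial_B\log F(j_i)\Big)^2 .
\]
Every term of $G$ is nonnegative by Lemma \ref{lem:F}(i). In particular $V(2N)\le V(N)$.

Suppose that the last claim fails. Then there is a sequence of blocks with $P\ge p$ and $V\ge\eta$ along which the right side of \eqref{eq:gain} tends to $0$. Pass to a limit as in Lemma \ref{lem:F}(iii). The limit has $F(g)\ge p$, so it is positive everywhere, and it has $V=\Var(B)\ge\eta$. By Fatou's lemma and continuity, $G(j)=0$ for every flow $j$ with integer charges.

For $s\in[0,1]$, consider the following unit flow from the bottom left block to the bottom right block. An amount $s$ goes directly, and the amount $1-s$ goes through the two top blocks. The bottom left block then has the vector $a(s)=se_1+(1-s)e_2$. Since $G=0$, we have $H_{a(s)}(B,B)=0$. As $H_{a(s)}$ is positive semidefinite, also $H_{a(s)}(B,e_1-e_2)=0$. In other words,
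\[
\frac d{ds}\,\partial_B\log F(a(s))=-\Cov(B,e_1-e_2)=-\frac V2 .
\]
The reflection exchanging left and right fixes $e_2$ and reverses $B$. Hence $\partial_B\log F(e_2)=0$, and integrating in $s$ gives $\partial_B\log F(e_1)=-V/2$.

Now take $s=1$. The four vectors $j_i$ are $e_1$, $-e_3$, $0$ and $0$. By evenness and the same reflection, $F(-e_3+rB)=F(e_1+rB)$ for all $r$, so $\partial_B\log F(-e_3)=-V/2$ as well. Also $\partial_B\log F(0)=0$. Therefore $G(j)\ge V^2>0$, a contradiction.
\end{proof}

\subsection{Reaching strong coupling}

\begin{prop}\label{prop:strong}
Let $v<8\pi$ and $p,\eta>0$. There is $K=K(\beta,v,p,\eta)$ such that, if $V(N_0)\le v$ and $P(N_0)\ge p$, then some $N\in[N_0,KN_0]$ satisfies
\begin{equation}\label{eq:strong}
U(N)+V(N)\le\eta,\qquad\av{\cos\theta^1}\ge1-\eta .
\end{equation}
\end{prop}

\begin{proof}
We consider the scales $N=2^kN_0$. At all of them $V(N)\le v$, by Lemma \ref{lem:Vdrop}. Along the scales $M^kN_0$, Lemma \ref{lem:Pgrow} shows that $P$ doubles when it is below $\delta$, and otherwise loses at most a fixed factor. Hence $P(N)\ge p'$ at all the scales considered, with $p'=p'(\beta,v,p)>0$. Lemma \ref{lem:Vdrop} now shows that for any $\eta'>0$ we have $U+V\le\eta'$ from some step on, and that this step is bounded in terms of $\beta$, $p'$ and $\eta'$. We work at these later scales.

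Put $f_q=F(qe_1)$ and $\tilde P(N)=f_1=\av{\cos\theta^1}$. We have $|\tilde P-P|\le\Var(e_1-g)^{1/2}\le C\sqrt{\eta'}$. In a $2\times2$ array, the difference between $\theta^1$ of the large block and $\theta^1$ of the bottom left block is a fixed sum of neutral functionals of the small blocks. So its variance is at most $C\eta'$. Keeping only the coupling between the two bottom blocks, with $t=1$, Lemma \ref{lem:glue} gives
\[
\tilde P(2N)\ge\frac{\sum_{q\in\Z}e^{-q^2/2}f_q\,(f_{q+1}+f_{q-1})/2}{\sum_{q\in\Z}e^{-q^2/2}f_q^2}-C\sqrt{\eta'} .
\]
By \eqref{eq:rsd}, we have $(f_{q+1}+f_{q-1})/2\ge f_qf_1$ for all $q$. For $q=1$, the inequality $f_2\ge f_1^4$ shows that the excess is at least $(1-f_1^2)^2/2$. Thus
\[
\tilde P(2N)\ge\tilde P(N)+c\tilde P(N)\big(1-\tilde P(N)^2\big)^2-C\sqrt{\eta'} .
\]
Choose $\eta'\le\eta$ small in terms of $p'$ and $\eta$. Then $\tilde P$ increases by a fixed amount at each step until it exceeds $1-\eta$.
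\end{proof}

\section{Exponential moments of the block averages}\label{sec:laplace}

For a finitely supported $h:\Z^2\to\R$, write $\Theta(h)=\sum_ih_i\Theta_i$, and define
\[
\|h\|_*=\sup_S\frac1s\sum_{i\in S}|h_i|,
\]
where the supremum is over all $s\ge1$ and all $s\times s$ squares $S\subset\Z^2$. For finitely supported $n:\Z^2\to\Z$, we have
\begin{equation}\label{eq:boxing}
\sum_i|h_in_i|\le\|h\|_*\|\nabla n\|_1 .
\end{equation}
Indeed, each connected component of a level set $\{|n|\ge k\}$ fits in a square whose side is at most the size of its edge boundary.

Some restriction on $h$ is necessary in the next proposition. A weak field acting on a large two-dimensional region would move that region to another well of the cosine.

\begin{prop}\label{prop:laplace}
There are $\eta,C_0>0$, depending only on $\beta$, such that if $N$ satisfies \eqref{eq:strong}, then for every finite $\Lambda$,
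\[
\av{e^{\Theta(h)}}_\Lambda\le e^{C_0\|h\|_2^2}\qquad\text{whenever }\|h\|_*\le\tfrac12 .
\]
\end{prop}

\begin{proof}
\emph{The comparison model.} Take a rectangle $\mathcal B\subset\Z^2$ that contains the support of $h$, and such that the squares $Q_i$, $i\in\mathcal B$, cover $\Lambda$. Put a block at each $i\in\mathcal B$, and set all variables to zero for $i\notin\mathcal B$. Insert the factor \eqref{eq:coupling} on every edge meeting $\mathcal B$. The measure $\av{\cdot}_\Lambda$ arises from this one by identifying and pinning vertices. By Lemma \ref{lem:ginibre}, it suffices to prove the bound for the comparison model, for one value of $t$.

Write $\theta_i^s=2\pi n_i+\xi_i^s$ and $\Theta_i=2\pi n_i+\xi_i^0$, with $n_i\in\Z$ and $\xi_i^1\in(-\pi,\pi]$. Let $\E$ denote the law under which the $\xi_i\in\R^5$ are independent, each with its law in a single block. This law is symmetric. By \eqref{eq:gauss}, all its exponential moments are bounded in terms of $\beta$. Call $i$ \emph{good} if $|\xi_i^s|\le1/t$ for $s=1,\dots,4$, and let $\chi_i$ be the indicator of this event. By \eqref{eq:strong},
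\begin{equation}\label{eq:bad}
\E(1-\chi_i)\le Ct^2\eta .
\end{equation}
We will choose $t\ge1$ large, and then $\eta$ small. The quantity to be bounded is $\Xi(h)/\Xi(0)$, where
\[
\Xi(h)=\sum_{n\in\Z^{\mathcal B}}\E\Big[e^{\sum_ih_i(2\pi n_i+\xi_i^0)}\prod_{e=\{i,k\}}e^{-\frac t2(2\pi(n_i-n_k)+\xi_i^s-\xi_k^{s'})^2}\Big].
\]

\emph{A polymer representation.} Write the factor of the edge $e=\{i,k\}$ as
\[
e^{-2/t}\big(\one_{n_i=n_k}\chi_i\chi_k+r_e\big).
\]
Then $r_e\ge0$. Expand the product, and call an edge active if the term $r_e$ is chosen. Say that two edges are adjacent if they share a vertex or lie on a common face. A \emph{polymer} $\gamma$ is a connected set of edges in this sense.

The gradient of $n$ is supported on the active edges. Its restriction to a component $\gamma$ of the active set has zero circulation around every face. So it is the gradient of a unique function $n^\gamma$ vanishing outside $\mathcal B$, and $n=\sum_\gamma n^\gamma$. The function $n^\gamma$ is supported in the bounding box of $\gamma$. Let $v(\gamma)$ be the set of vertices of $\gamma$ in $\mathcal B$, and put $y_i(h)=\E[\chi_ie^{h_i\xi_i^0}]$. Up to a factor independent of $h$,
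\[
\Xi(h)=\prod_{i\in\mathcal B}y_i(h)\sum_{\{\gamma\}}\prod_\gamma\frac{w_h(\gamma)}{\prod_{i\in v(\gamma)}y_i(h)} ,
\]
where the sum is over families of disjoint, mutually non-adjacent polymers, and
\[
w_h(\gamma)=\sum_{n^\gamma}\E\Big[\chi^\gamma\cosh X\prod_{e\in\gamma}r_e\Big],\qquad X=2\pi\sum_ih_in_i^\gamma+\sum_{i\in v(\gamma)}h_i\xi_i^0 .
\]
Here $\chi^\gamma$ is the product of the $\chi_i$ over those $i\in v(\gamma)$ that have an edge outside $\gamma$. We replaced $e^X$ by $\cosh X$ using the symmetry $(n^\gamma,\xi)\mapsto(-n^\gamma,-\xi)$.

By the same symmetry and \eqref{eq:bad}, we have $\frac12\le y_i(0)\le y_i(h)\le y_i(0)e^{Ch_i^2}$. All weights are nonnegative, and $w_h\ge w_0$. Replace $y_i(h)$ by $y_i(0)$ in the denominators, write $w_h=w_0+(w_h-w_0)$, and drop the compatibility constraints that involve a polymer of the second kind. This gives
\begin{equation}\label{eq:ratio}
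\log\frac{\Xi(h)}{\Xi(0)}\le C\|h\|_2^2+\sum_\gamma4^{|\gamma|}\big(w_h(\gamma)-w_0(\gamma)\big).
\end{equation}

\emph{The weight of a polymer.} Let $S=2\pi\|\nabla n^\gamma\|_1+\sum_{i\in v(\gamma)}|\xi_i^0|$, and let $\|h\|_\gamma$ be the $\ell^2$ norm of $h$ on the bounding box of $\gamma$. By \eqref{eq:boxing} we have $|X|\le S/2$, and trivially $|X|\le C|\gamma|^2\|h\|_\gamma S$. Therefore
\[
\cosh X-1\le X^2e^{|X|}\le C|\gamma|^4\|h\|_\gamma^2\,e^S .
\]
Now sum over the increments of $n^\gamma$ on the edges of $\gamma$ independently. We get
\[
w_h(\gamma)-w_0(\gamma)\le C|\gamma|^4\|h\|_\gamma^2\ \E\prod_{e\in\gamma}Y_e,\qquad Y_e=e^{|\xi_i^0|+|\xi_k^0|}\sum_{l\in\Z}r_e(l)\,e^{2\pi|l|},
\]
where $r_e(l)$ is the value of $r_e$ when $n_i-n_k=l$.

If $i$ and $k$ are both good, the sum over $l$ is at most
\[
e^{2/t}-1+e^{2/t}\sum_{l\ne0}e^{-t(2\pi|l|-2/t)^2/2+2\pi|l|},
\]
which tends to $0$ as $t\to\infty$. In all cases the sum is at most $C\exp(|\xi_i^s|+|\xi_k^{s'}|)$, uniformly in $t\ge1$. By \eqref{eq:bad} and the Cauchy--Schwarz inequality, for any $\epsilon>0$ we can thus choose $t$, and then $\eta$, so that $\E Y_e^4\le\epsilon^4$ for every edge.

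The edges of $\Z^2$ split into four matchings, and within a matching the $Y_e$ are independent. H\"older's inequality gives $\E\prod_{e\in\gamma}Y_e\le\epsilon^{|\gamma|}$. There are at most $C^l$ polymers with $l$ edges whose bounding box contains a given point. So for small $\epsilon$ the sum in \eqref{eq:ratio} is at most $C\|h\|_2^2$.
\end{proof}

\section{Concluding the proof of Theorem \ref{th:key}}\label{sec:decay}

\subsection{Test functions adapted to a path}
This subsection is deterministic. A \emph{segment of size $n$} is a self-avoiding nearest neighbour path $\gamma$ in $\Z^2$ whose bounding box has longer side of length $n$. For $h\ge0$, we write $h(\gamma)=\sum_{i\in\gamma}h_i$. We construct a small family of test functions such that every segment has a large overlap with one of them. We first do so at one fixed scale.

\begin{lem}\label{lem:leaf}
Given $a,\Gamma,\tau,\delta>0$, there are an integer $L\ge4$ and a finite family $\cH_0$ of pairs $(h,u)$, with $u>0$, $h\ge0$ supported in $[-L,2L]^2$ and $\|h\|_*\le\tau$, such that
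\begin{equation}\label{eq:leafsum}
\sum_{(h,u)\in\cH_0}\exp\big(\Gamma\|h\|_2^2-au\big)\le\delta,
\end{equation}
and every segment $\gamma$ of size $L$ starting in $[0,L)^2$ has $h(\gamma)\ge u$ for some $(h,u)\in\cH_0$.
\end{lem}

\begin{proof}
We will choose a small $\lambda>0$, then a large integer $\ell$, and then a large integer $A$. Put $J=4A^2\ell$ and $L=A^J$. All segments in question lie in $S=[-L,2L]^2$.

\emph{Long segments.} Include the pair $h=(\lambda/L)\one_S$, $u=\lambda\ell$. It serves all segments with at least $\ell L$ vertices. It has $\|h\|_*\le4\lambda$, and its contribution to \eqref{eq:leafsum} is at most $\exp(16\Gamma\lambda^2-a\lambda\ell)$. This is less than $\delta/2$ once $\ell$ is large in terms of $\lambda$.

\emph{Short segments.} Parametrize any other segment at unit speed, and keep it constant after its end, so as to obtain a $1$-Lipschitz map $\gamma:[0,\ell L]\to S$. Let $\gamma_j$ be its piecewise linear interpolation at time mesh $L/A^j$, for $0\le j\le J$. The derivatives $\gamma_j'$ form a martingale, so
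\[
\sum_{j=1}^J\|\gamma_j'-\gamma_{j-1}'\|_{L^2}^2\le\ell L .
\]
Fix $j$ whose term is at most $\ell L/J=L/(4A^2)$, and put $r=L/A^j$.

Call an interval of the mesh $Ar$ \emph{bad} if the integral of $|\gamma_j'-\gamma_{j-1}'|^2$ over it exceeds $r/A$. The bad intervals have total length at most $L/4$. On the other intervals, $|\gamma_j-\gamma_{j-1}|\le r$ by the Cauchy--Schwarz inequality. Also $|\gamma-\gamma_j|\le r$ everywhere. Round the vertices of the polygon $\gamma_{j-1}$ to $r\Z^2$, and let $T$ be the set of lattice points of $S$ within distance $3r$ of the rounded polygon. Then $T$ contains the points visited by $\gamma$ outside the bad intervals, and $|T|\le C_1\ell Lr$ for an absolute constant $C_1\ge1$.

Suppose that the longer side of the bounding box of $\gamma$ is horizontal; the other case is symmetric. Then $\gamma$ meets $L+1$ columns. At most $L/4$ columns contain more than $4C_1\ell r$ points of $T$. Let $T'$ be $T$ with those columns removed. Then $\gamma$ has at least $L/2$ points in $T'$, so it is served by the pair
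\[
h=\frac\lambda{\ell r}\one_{T'},\qquad u=\frac{\lambda L}{2\ell r}=\frac{\lambda A^j}{2\ell}.
\]
Include all pairs that arise in this way. The column sums of $h$ are at most $4C_1\lambda$, so $\|h\|_*\le4C_1\lambda$. Moreover $\|h\|_2^2\le C_1\lambda^2A^j/\ell$. We choose $\lambda\le\min\{\tau/(4C_1),\,a/(4C_1\Gamma)\}$, which does not involve $\ell$. Then $\|h\|_*\le\tau$ and
\[
\Gamma\|h\|_2^2-au\le-\frac{a\lambda A^j}{4\ell}.
\]

The pair is determined by $j$, the direction and the rounded polygon. The polygon has at most $(A^j+2)^2$ possible starting points. It has $\ell A^{j-1}$ steps, with at most $(2A+3)^2$ choices for each. So these pairs contribute to \eqref{eq:leafsum} at most
\[
2\sum_{j\ge1}(A^j+2)^2\exp\Big(A^j\Big(\frac{2\ell\log(2A+3)}A-\frac{a\lambda}{4\ell}\Big)\Big),
\]
which tends to $0$ as $A\to\infty$.
\end{proof}

To pass to larger scales, we must select many pieces of a path without letting them fill a two-dimensional region.

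\begin{lem}\label{lem:tree}
Given $a,\Gamma,\tau>0$, there is $L\ge4$ with the following property. For each $n=2^kL$ there is a finite family $\cH$ of pairs $(h,u)$, with $h\ge0$ finitely supported and $\|h\|_*\le\tau$, such that
\begin{equation}\label{eq:treesum}
\sum_{(h,u)\in\cH}\exp\big(\Gamma\|h\|_2^2-au\big)\le e^{-n/L},
\end{equation}
and every segment $\gamma$ of size $n$ starting at $0$ has $h(\gamma)\ge u$ for some $(h,u)\in\cH$.
\end{lem}

\begin{proof}
Consider a segment of even size $\rho$. Cut its bounding box in half by a line perpendicular to a longer side. The segment crosses each of the two closed strips of width $\rho/2$ adjacent to the line. Stop each crossing at the first time that its own bounding box has a side of length $\rho/2$. This gives two sub-segments of size $\rho/2$, one on each side of the line. Iterating, we associate with $\gamma$ a binary tree of segments, with $n/L$ leaves of size $L$.

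We claim that a square $S$ of side $s\ge L$ meets the bounding boxes of at most $8s/L$ leaves. The nodes whose boxes meet $S$ form a subtree. This subtree can branch at a node only if the cutting line of the node meets $S$. Suppose that it branches at a vertical line. Every descendant lies on one side of that line. So if a descendant of size $\rho$ also has a vertical cutting line meeting $S$, then $\rho/2\le s$. The same holds for horizontal lines. Along any line of descent, there are therefore at most two branchings at nodes of size greater than $2s$. Hence the leaves in question descend from at most four nodes of size at most $2s$, and the claim follows.

For each node, record the cell of the grid $L\Z^2$ that contains its starting point. Given the cell of a node of size $2^jL$, there are at most $(2^{j+1}+3)^2$ choices for the cell of each child. The number of possible records is thus at most
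\[
\exp\Big(\frac nL\sum_{j\ge1}4\cdot2^{-j}\log(2^{j+1}+3)\Big)=e^{C_2n/L},
\]
with $C_2$ an absolute constant.

Let $\cH_0$ be a family from Lemma \ref{lem:leaf}, with parameters $a,\Gamma',\tau',\delta$. For each record that comes from a segment, and each choice of one pair $(h_b,u_b)\in\cH_0$ for every leaf $b$, translate $h_b$ to the cell of $b$. Include in $\cH$ the pair
\[
h=\sum_bh_b,\qquad u=\sum_bu_b .
\]
Every segment of size $n$ starting at $0$ is served by one of these pairs.

The support of $h_b$ lies within distance $3L$ of the leaf $b$. By the claim, a square of side $s\ge L$ meets at most $Cs/L$ of the supports. In particular they have bounded overlap. Also, each $h_b$ has total sum at most $4L\tau'$. It follows that $\|h\|_*\le C_3\tau'$ and $\|h\|_2^2\le C_3\sum_b\|h_b\|_2^2$, with $C_3$ absolute. Take $\tau'=\tau/C_3$, $\Gamma'=C_3\Gamma$ and $\delta=e^{-C_2-1}$. Then the sum in \eqref{eq:treesum} is at most $e^{C_2n/L}\delta^{n/L}=e^{-n/L}$.
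\end{proof}

\subsection{Concluding the proof}

\begin{proof}[Proof of Theorem \ref{th:key}]
Take $\eta$ from Proposition \ref{prop:laplace}, and then $N$ from Proposition \ref{prop:strong}. Proposition \ref{prop:laplace} gives $\av{e^{\Theta_i/2}}_\Lambda\le C$, and hence $\av{\Theta_i^2}_\Lambda\le C$. It remains to bound $\av{\Theta_0\Theta_j}_\Lambda$. By Lemma \ref{lem:fkg}, we may take $\Lambda$ as large as we wish, depending on $j$. We drop it from the notation. Let $a=cZ_R^{-2}$ be the lower bound of Lemma \ref{lem:rect}.

\emph{A bound on the mass of a cluster.} For a nonnegative function $G$ of the cluster and the configuration, define
\[
\cR[G]=\Big\langle\sum_\cC\mu_0(\cC)G(\cC)\Big\rangle=N^{-2}\sum_{x\in Q_0}\big\langle|\ph_x|\,G(\cC_x)\big\rangle,
\]
where $\cC_x$ is the cluster of $x$. This is a finite positive measure. For $h\ge0$, put $\mu_h=\sum_ih_i\mu_i$. Averaging over the signs of the clusters gives
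\[
\av{\Theta_0e^{\Theta(h)}}=\Big\langle\sum_\cC\mu_0(\cC)\sinh\mu_h(\cC)\prod_{\cC'\ne\cC}\cosh\mu_h(\cC')\Big\rangle\ge\cR[\sinh\mu_h].
\]
By the Cauchy--Schwarz inequality and Proposition \ref{prop:laplace},
\begin{equation}\label{eq:sinh}
\cR[\sinh\mu_h]\le Ce^{2C_0\|h\|_2^2}\qquad\text{if }h\ge0\text{ and }\|h\|_*\le\tfrac14 .
\end{equation}

\emph{A long cluster has mass wherever it goes.} Let $\cV(\cC)$ be the set of $i$ such that $\cC$ meets $Q_i$. Let $E_n$ be the event that $\cV(\cC)$ contains a point at $\ell^\infty$ distance at least $n$ from $0$. Apply Lemma \ref{lem:tree} with this $a$, with $\tau=1/100$ and with $\Gamma=1250\,C_0$. Fix $n=2^kL$ and $(h,u)\in\cH$, and define
\[
E=E_n\cap\Big\{\sum_{i\in\cV(\cC)}h_i\ge u\Big\},\qquad h^+_k=\sum_{i:\,|i-k|_\infty\le2}h_i .
\]
For a fixed root $x$, the event $E$ is increasing in $\omega$. We have $\|h^+\|_*\le\frac14$ and $2C_0\|h^+\|_2^2\le\Gamma\|h\|_2^2$.

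For each $i$, consider the four rectangles $R_{i,1},\dots,R_{i,4}$ made of five squares that run along the four sides of $Q_i$ and are centered at its neighbours. Let $A_{i,s}$ be the increasing event that $\cC$ contains a path crossing the middle three squares of $R_{i,s}$ in the short direction. If $E_n$ holds and $i\in\cV(\cC)$, then $\cC$ joins $Q_i$ to the complement of the surrounding $3\times3$ array of squares. So at least one of the events $A_{i,s}$ occurs.

On $A_{i,s}$, every open path in $R_{i,s}$ between its two end squares meets the crossing, by planarity. Therefore all the sites counted in $X_{R_{i,s}}$ belong to $\cC$. The end squares of the four rectangles are distinct, and their indices are within $\ell^\infty$ distance $2$ of $i$. Hence
\[
\mu_{h^+}(\cC)\ge\sum_ih_i\sum_{s=1}^4\one_{A_{i,s}}X_{R_{i,s}} .
\]
For each root $x$, the functions $|\ph_x|\one_E\one_{A_{i,s}}$ and $X_{R_{i,s}}$ are both increasing in $(|\ph|,\omega)$. For $\Lambda$ large enough, Lemmas \ref{lem:fkg} and \ref{lem:rect} give
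\[
\cR[\one_E\,\mu_{h^+}]\ge a\sum_ih_i\sum_{s=1}^4\cR[\one_E\one_{A_{i,s}}]\ge a\,\cR\Big[\one_E\sum_{i\in\cV(\cC)}h_i\Big]\ge au\,\cR[\one_E].
\]

\emph{Long clusters are exponentially rare.} Since $\sinh$ is convex and increasing on $[0,\infty)$, Jensen's inequality and \eqref{eq:sinh} yield
\[
\cR[\one_E]\sinh(au)\le\cR[\sinh\mu_{h^+}]\le Ce^{\Gamma\|h\|_2^2}.
\]
By \eqref{eq:treesum} we have $au\ge1$, so $\cR[\one_E]\le C\exp(\Gamma\|h\|_2^2-au)$.

On $E_n$, the connected set $\cV(\cC)$ contains a segment of size $n$ starting at $0$. Thus the events $E$, as $(h,u)$ ranges over $\cH$, cover $E_n$. Summing and using \eqref{eq:treesum},
\[
\cR[\one_{E_n}]\le Ce^{-n/L}.
\]

Finally, let $|j|_\infty\ge L$, and let $n=2^kL$ be maximal with $n\le|j|_\infty$. Since $\mu_j^2\le C\sinh(\mu_j/4)$, the bound \eqref{eq:sinh} gives $\cR[\mu_j^2]\le C$. Therefore
\[
\av{\Theta_0\Theta_j}=\cR[\mu_j\one_{E_n}]\le\cR[\mu_j^2]^{1/2}\,\cR[\one_{E_n}]^{1/2}\le Ce^{-|j|_\infty/(4L)} .
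\]
For $|j|_\infty<L$, the same bound follows from the bound on the variances. The number $L$ depends only on $a$ and $C_0$, that is, on $\beta$ and on an upper bound for $Z_R$. This completes the proof.
\end{proof}

\end{document}
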